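\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trd}{trd}

\title{Double affine Hecke algebras at roots of unity: centers and irreducible representations}
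\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the double affine Hecke algebra $H_{q,\tau}$ when $q$ is a root of unity of any order $\ell$ and $\tau$ is arbitrary. For every root system we prove that the spectrum of the center has symplectic singularities, that $H_{q,\tau}$ is Azumaya over its smooth locus, and that the Satake isomorphism holds. For $GL_n$ we identify this spectrum with the possibly singular relativistic Calogero--Moser space with parameter $\tau^{2\ell}$, and we classify the irreducible representations over each of its points by tuples of regular partitions with empty core. This gives all finite dimensional irreducible representations of the algebra of $GL_n$, for all values of $q$ and $\tau$.
\end{abstract}

\maketitle

\section*{Introduction}

Etingof and Ginzburg \cite{EG} identified the center of the classical rational Cherednik algebra of $S_n$ with the ring of functions on the Calogero--Moser space. Oblomkov \cite{O} carried this over to Cherednik's double affine Hecke algebra $H=H_{q,\tau}$, under two assumptions: $q=1$, and $\tau$ is not a root of unity. For any root system he proved that the center $Z$ is a normal Cohen--Macaulay domain, that it is isomorphic to the spherical subalgebra $\mathbf eH\mathbf e$, and that $H=\End_Z(H\mathbf e)$. For $GL_n$ he proved that $\Spec Z$ is the relativistic Calogero--Moser space and that $H$ is an Azumaya algebra.

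Analogous results for $q=1$ and generic parameters were later obtained for cyclotomic algebras by Braverman, Etingof and Finkelberg \cite{BEF}, and for the root system $C^\vee C_n$ by Chalykh and Ryan \cite{CR}. Other roots of unity $q$ were studied in rank one in \cite{Ch,EOR}. For $GL_n$, Varagnolo and Vasserot \cite{VV} related $H$ to Azumaya algebras on deformed Hilbert schemes, assuming that the order of $q$ is large and restricting the parameters. For elliptic algebras, Rains \cite[Theorem 6.15]{R} showed that the center at a torsion value of $q$ is the center of an algebra with trivial $q$. Lonergan \cite{Lo} constructed a central map of the same kind for $K$-theoretic Coulomb branches.

In the present paper $q$ is any root of unity and $\tau$ is arbitrary. This is the whole range in which $Z\ne\CC$. For every root system we prove that $\Spec Z$ has symplectic singularities and that $H$ is Azumaya over the smooth locus. We also prove the Satake isomorphism and the double centralizer property, in a form which makes sense when $\mathbf e$ does not exist (Theorem~\ref{general}). For $GL_n$, put $t=\tau^2$ and $\sigma=t^\ell$, where $\ell$ is the order of $q$. We show that $\Spec Z$ is the space of semisimple pairs $\sX,\sY\in GL_n$ with $\operatorname{rk}(\sX\sY-\sigma\sY\sX)\le1$, up to conjugation (Theorem~\ref{iso}).

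Our main result is the classification of irreducible representations for $GL_n$ (Theorem~\ref{main}). Let $e$ be the order of $\sigma$ and $m$ the order of $t$, with $m=\infty$ if $t=1$. Given a semisimple pair as above, let $k_1,\dots,k_r$ be the multiplicities of its irreducible summands on which $\sX\sY=\sigma\sY\sX$. \emph{The irreducible $H$-modules with this central character are labelled by the tuples $(\lambda^1,\dots,\lambda^r)$, where $\lambda^i$ is an $m$-regular partition of $k_ie$ with empty $e$-core.} If $q$ is not a root of unity, $H$ has no finite dimensional modules, so all parameter values are covered. It follows that the Azumaya locus equals the smooth locus except when $t=-1$. We do not compute the dimensions of the modules over singular points, and for other root systems we classify only the modules over smooth points.

The codimension two argument of Section~\ref{sgen} comes from \cite{O}. Theorem~\ref{frob} is the trigonometric counterpart of the theorem of Rains, and we give a direct proof of it. Symplectic singularities were established for homological Coulomb branches by Bellamy \cite{Bel}, and for a large class of multiplicative quiver varieties by Kaplan and Schedler \cite{KS}. For the classification we move the central character along its symplectic leaf, as in Brown and Gordon \cite{BG}, until it reaches a torus fixed point in a partial compactification of $\Spec Z$. This compactification comes from the subalgebra of Baker and Forrester \cite{BF,BEF}. At the fixed point one can use lowest weights, as Gordon \cite{Gor} did in the rational case.

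\section{Definitions}

\subsection{The general double affine Hecke algebra}\label{defgen}
We fix reduced irreducible root systems $R=\{\alpha\}$, $R'=\{\alpha'\}$ with the same Weyl group $W$, lattices $\Lambda,\Lambda'$ of rank $n$, and a set $S$ of affine roots, of one of the following kinds.
\begin{enumerate}
\item[(a)] $\alpha'=\alpha^\vee$ and $S=\{\alpha+r\nu_\alpha\delta\mid r\in\ZZ\}$, where $\nu_\alpha=(\alpha,\alpha')/2$. The lattice $\Lambda$ lies between the root and weight lattices of $R$, and $\Lambda'$ between those of $R'$.
\item[(b)] The same, with $\alpha'=\alpha$ and short roots of squared length $2$.
\item[(c)] Type $C^\vee C_n$. Here $R=R'=B_n$, $\Lambda=\Lambda'=\ZZ^n$, and $S$ consists of the roots $\pm\epsilon_i\pm\epsilon_j+r\delta$ and $\pm\epsilon_i+\frac r2\delta$.
\item[(d)] Type $GL_n$. This is (a) for $A_{n-1}$, but with $\Lambda=\Lambda'=\ZZ^n$.
\end{enumerate}
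We call $\alpha$ the gradient of $\alpha+r\delta$. Put $q^r=\exp(hr)$ and $X^{\mu+r\delta}=q^rX^\mu$. The phrase ``$q$ is a root of unity'' means $h\in2\pi i\QQ$, and ``$q=1$'' means $h=0$.

Let $\widetilde W=W\ltimes\Lambda'$. We write $P^\lambda$ for its translations, $a_i$ and $s_i$ for the simple affine roots and reflections, and $\Omega$ for the subgroup of elements of length zero. Let $\mathcal D$ be the smash product of $\widetilde W$ with the fraction field of $\CC[X^\Lambda]$, so that $P^\lambda X^\mu=q^{-(\lambda,\mu)}X^\mu P^\lambda$. For $a\in S$ put
$$c_a=\frac{(1-\tau_a\upsilon_aX^a)(1+\tau_a\upsilon_a^{-1}X^a)}{\tau_a(1-X^{2a})}.$$
In general $\upsilon_a=\tau_a\in\CC^*$ depends only on the length of the gradient, and then $c_a=(\tau_a^{-1}-\tau_aX^a)/(1-X^a)$. The exception is case (c), where the roots $\pm\epsilon_i+\frac r2\delta$ carry arbitrary nonzero parameters $(\tau_n,\upsilon_n)$ for even $r$ and $(\tau_0,\upsilon_0)$ for odd $r$.

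\begin{defi}
The algebra $H=H_{q,\tau}$ is the subalgebra of $\mathcal D$ generated by $\CC[X^\Lambda]$, $\Omega$ and the elements $T_i=\tau_{a_i}+c_{a_i}(s_i-1)$. Its center is denoted by $Z$. The $T_i$ with $a_i\in R$ generate the finite Hecke algebra $A$.
\end{defi}

We need three standard facts \cite[Chapters 3, 4]{Mac}, \cite{Ch}. They are usually stated for generic parameters and the largest lattices. They specialize to all parameters and restrict to smaller lattices.

\smallskip
(F1) There are commuting elements $Y^\lambda$, $\lambda\in\Lambda'$, with $Y^{\lambda+\mu}=Y^\lambda Y^\mu$. Multiplication, in any order, identifies $\CC[X^\Lambda]\otimes\CC[Y^{\Lambda'}]\otimes A$ with $H$.

(F2) There is an anti-isomorphism $\varepsilon$ from $H$ to an algebra of the same kind, with the same $q$ and with $\Lambda,\Lambda'$ interchanged. It sends $X^\mu\mapsto Y^{-\mu}$, $Y^\lambda\mapsto X^{-\lambda}$, and fixes the generators of $A$.

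(F3) Let $P^\lambda=s_{i_1}\cdots s_{i_k}u$, $u\in\Omega$, be a reduced expression, and put $b_j=s_{i_1}\cdots s_{i_{j-1}}a_{i_j}$. Then $Y^\lambda=T_{i_1}^{\eta_1}\cdots T_{i_k}^{\eta_k}u$, where $\eta_j=1$ if the gradient of $b_j$ is negative and $\eta_j=-1$ otherwise. Equivalently,
\begin{equation}\label{walk}
Y^\lambda=\prod_{j=1}^k\bigl(c_{b_j}+(\tau_{b_j}^{\eta_j}-c_{b_j})s_{b_j}\bigr)\cdot P^\lambda .
\end{equation}
The set $S(\lambda)=\{b_j\}$ is a union of strings, one for each $\alpha$ with $(\alpha,\lambda)<0$. The string consists of the $\alpha+r\delta\in S$ with $r$ in a half-open interval of length $|(\alpha,\lambda)|$.

\subsection{The algebra corresponding to $GL_n$}
In case (d) there is one parameter $\tau$, and we put $t=\tau^2$. The group $\Omega$ is generated by $\pi=P_1s_1\cdots s_{n-1}$. With $1\le i<n$ we have
\begin{gather*}
(T_i-\tau)(T_i+\tau^{-1})=0,\quad T_iX_iT_i=X_{i+1},\quad \pi X_i=X_{i+1}\pi,\quad \pi X_n=q^{-1}X_1\pi,\\
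\pi T_{i-1}=T_i\pi,\quad \pi T_{n-1}=T_0\pi,\quad Y_1=\pi T_{n-1}\cdots T_1,\quad Y_{i+1}=T_i^{-1}Y_iT_i^{-1}.
\end{gather*}
This is the algebra of \cite{O}. Since $\pi^nX_1\pi^{-n}=q^{-1}X_1$, it has no finite dimensional modules unless $q$ is a root of unity.

\subsection{The Calogero--Moser space}
For $\sigma\in\CC^*$ let $\cM_\sigma$ be the closed subscheme of $GL_n\times GL_n\times\CC^n\times(\CC^n)^*$ given by
\begin{equation}\label{CMeq}
\sX\sY-\sigma\sY\sX=uv .
\end{equation}

\begin{defi}
The Calogero--Moser space is $CM_{n,\sigma}=\Spec\cO(\cM_\sigma)^{GL_n}$.
\end{defi}

After interchanging the two matrices, the space $CM_\tau$ of \cite{O} becomes $CM_{n,\tau^2}$. For a symmetric polynomial $f$ we write $f(\sX)$ for its value on the eigenvalues of $\sX$. The elementary symmetric polynomials are denoted by $f_1,\dots,f_n$.

\section{Properties of the Calogero--Moser space}

Fix $\ell\ge1$, and put $K=\CC[\tau^{\pm1}]$ and $\sigma=\tau^{2\ell}$. The schemes $\cM_\sigma$ are the fibers of a family $\cM$ over $\Spec K$. In this section we describe the ring $\cO(\cM)^{GL_n}$ as an integral closure.

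\subsection{Local coordinates}
Let $\cM^\circ\subset\cM$ be the open set where the eigenvalues of $\sX$ satisfy $x_i\ne x_j$ and $x_i\neq\sigma x_j$ for $i\ne j$. For diagonal $\sX$, equation \eqref{CMeq} reads
\begin{equation}\label{chart}
\sY_{ij}=\frac{u_iv_j}{x_i-\sigma x_j}\quad(i\ne j),\qquad u_iv_i=(1-\sigma)x_i\sY_{ii}.
\end{equation}
Define $p_i$ by $\sY_{ii}=p_i\prod_{j\ne i}c_{ij}$, where $c_{ij}=\tau^{-\ell}(x_i-\sigma x_j)/(x_i-x_j)$. The Cauchy determinant formula, applied to the principal minors of $\sY$, gives
\begin{equation}\label{RS}
f_r(\sY)=\sum_{|I|=r}\ \prod_{i\in I,\,j\notin I}c_{ij}\prod_{i\in I}p_i .
\end{equation}
In particular $\sY$ is invertible if and only if all $p_i\ne0$. By \eqref{chart}, the fiber $\cM_\sigma^\circ$ is smooth and connected for $\sigma\ne1$, and generically smooth for $\sigma=1$. Where $\sigma\neq1$, the invariant functions on $\cM^\circ$ are the symmetric functions of the pairs $(x_i,p_i)$.

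\subsection{Normality}

\begin{lem}\label{comp}
Every irreducible component of $\cM_\sigma$ has dimension $n^2+2n$ and meets $\cM_\sigma^\circ$.
\end{lem}
\begin{proof}
A component $\mathcal C$ has dimension at least $n^2+2n$, by counting equations. Let $b\le n$ be the dimension of the set of characteristic polynomials of $\sX$ on $\mathcal C$. Put $\mathfrak z(\sX,v)=\{\Phi\in\mathfrak{gl}_n\mid[\Phi,\sX]=0,\ v\Phi=0\}$. Let $a$ and $a'$ be the dimensions of $\mathfrak z(\sX,v)$ and $\mathfrak z(\sX,v\sY^{-1})$ at a general point of $\mathcal C$.

The pairs $(\sX,v)$ with a given characteristic polynomial form finitely many $GL_n$-orbits \cite[\S2]{GG}. Hence the image of $\mathcal C$ under $(\sX,v)$ has dimension at most $b+n^2-a$. For fixed $(\sX,v)$, equation \eqref{CMeq} is linear in $(\sY,u)$. By trace duality its solution space has dimension
$$n+\dim\{\Phi\mid \Phi\sX=\sigma\sX\Phi,\ v\Phi=0\}.$$
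For such $\Phi$ we have $\sX\sY\Phi=\sigma\sY\sX\Phi=\sY\Phi\sX$, so $\sY\Phi\in\mathfrak z(\sX,v\sY^{-1})$. Therefore $\dim\mathcal C\le n^2+n+b+a'-a$.

The map $(\sX,\sY,u,v)\mapsto(\sX,\sY^{-1},-\sigma^{-1}\sY^{-1}u,v\sY^{-1})$ is an isomorphism $\cM_\sigma\to\cM_{1/\sigma}$ which interchanges $a$ and $a'$. So $\dim\mathcal C\le n^2+n+b$. This forces $b=n$, and both claims follow.
\end{proof}

\begin{lem}\label{smooth}
The scheme $\cM_\sigma$ is smooth at every point where $\ker v$ contains no nonzero subspace invariant under $\sX$ and $\sY$. If $\sigma^j\ne1$ for $1\le j\le n$, it is smooth everywhere.
\end{lem}
\begin{proof}
A matrix $\Phi$ orthogonal to the image of the differential of \eqref{CMeq} satisfies $\Phi\sX=\sigma\sX\Phi$, $\sY\Phi=\sigma\Phi\sY$ and $v\Phi=0$. So its image is an invariant subspace of $\ker v$. On such a subspace $\sX\sY=\sigma\sY\sX$, and taking determinants gives $\sigma^j=1$, where $j$ is its dimension.
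\end{proof}

The next lemma is a variant of an argument of Guralnick \cite{Gu}.

\begin{lem}\label{triang}
Let $\sX,\sY$ be matrices with $\operatorname{rk}(\sX\sY-\sigma\sY\sX)\le1$. If $\sX$ is nilpotent or $\sigma=1$, they are simultaneously triangularizable.
\end{lem}
\begin{proof}
By induction it suffices to find a proper nonzero invariant subspace when $n>1$. We may assume that $\sX$ is singular (if $\sigma=1$, subtract an eigenvalue) and nonzero. Write the equation as \eqref{CMeq}. If $v(\ker\sX)=0$, then $\sY$ preserves $\ker\sX$. Otherwise $u$ lies in the image of $\sX$, and $\sY$ preserves this image.
\end{proof}

\begin{prop}\label{closure}
The ring $\cO(\cM)^{GL_n}$ is the integral closure of
$$K[f_r(\sX),\,f_r(\sY),\,\det\sX^{-1},\,\det\sY^{-1}]$$
in the field $\CC(\tau,x,p)^{S_n}$.
\end{prop}
\begin{proof}
By Lemma~\ref{comp}, $\cM$ is a complete intersection, flat over $K$. Its fibers are generically smooth, and all but finitely many are smooth and connected. So $\cM$ is irreducible and smooth in codimension one, hence normal. Thus the ring of invariants is a normal domain, and \eqref{chart} gives its fraction field.

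It remains to prove finiteness. The invariants are generated by traces of words in $\sX^{\pm1},\sY^{\pm1}$ and by the functions $vwu$, where $w$ is such a word. Since $vwu=\tr(w(\sX\sY-\sigma\sY\sX))$, traces suffice. Now drop the condition that $\sX,\sY$ be invertible. The ring of invariants becomes a finitely generated graded $K$-algebra, generated by traces of positive words. By Lemma~\ref{triang} these traces vanish wherever all $f_r(\sX)$ and $f_r(\sY)$ do. By the graded Nakayama lemma the ring is finite over $K[f_r(\sX),f_r(\sY)]$. Inverting the determinants finishes the proof.
\end{proof}

\subsection{Points of $CM_{n,\sigma}$}\label{points}
Since traces generate the invariants, the points of $CM_{n,\sigma}$ are the conjugacy classes of semisimple pairs $(\sX,\sY)$ with $\operatorname{rk}(\sX\sY-\sigma\sY\sX)\le1$.

Let $e\le\infty$ be the order of $\sigma$. Irreducible pairs with $\sX\sY=\sigma\sY\sX$ exist only if $e<\infty$. They have size $e$ and are classified by $\zeta=(x,y)\in(\CC^*)^2$, where $\sX^e=x$ and $\sY^e=y$. We denote them by $E_\zeta$. Every point can therefore be written as
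\begin{equation}\label{decomp}
E_0\oplus E_{\zeta_1}^{\oplus k_1}\oplus\dots\oplus E_{\zeta_r}^{\oplus k_r},\qquad n_0=\dim E_0=n-e\textstyle\sum k_i .
\end{equation}
Here the $\zeta_i$ are distinct, and $E_0$ is zero or irreducible with $\sX\sY\ne\sigma\sY\sX$. We call the partition $\kappa=(k_1,\dots,k_r)$ the \emph{type} of the point, and write $\Sigma_\kappa$ for the set of points of this type.

If $\sigma=1$, then $n_0=0$ by Lemma~\ref{triang}. If $\sigma\ne1$, the possible $E_0$ of a given dimension form an open set $CM^{irr}_{n_0}\subset CM_{n_0,\sigma}$. It is nonempty by \eqref{chart} and connected by Lemma~\ref{comp}. It is smooth by Lemma~\ref{smooth}, since $GL_{n_0}$ acts freely over it.

\section{Results for an arbitrary root system}\label{sgen}

From now on $q$ is a root of unity. Put
$$\Lambda_0=\{\mu\in\Lambda\mid q^{(\mu,\Lambda')}=1\},\qquad \Lambda'_0=\{\lambda\in\Lambda'\mid q^{(\Lambda,\lambda)}=1\}.$$
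These sublattices have the same index $N$. Put $d=N|W|$. The finite group $G=\widetilde W/\Lambda_0'$ has order $d$ and acts faithfully on $\Spec\CC[X^\Lambda]$. It follows that the center of $\mathcal D$ lies in the field $F=\CC(X^{\Lambda_0},P^{\Lambda_0'})^W$ and generates it. Since all $c_a\neq0$, the algebra $H$ spans $\mathcal D$ over the rational functions of $X$. Hence $Z$ is the intersection of $H$ with the center of $\mathcal D$.

\subsection{Formulation of the theorem}
Let $M=H\otimes_A\CC$, where $T_i$ acts on $\CC$ by $\tau_{a_i}$, and let $\mathsf S=\End_H(M)^{op}$. If the symmetrizer $\mathbf e\in A$ exists, then $M=H\mathbf e$ and $\mathsf S=\mathbf eH\mathbf e$.

Recall that a normal variety has \emph{symplectic singularities} if its smooth locus carries a symplectic form which extends regularly to a resolution. Such singularities are rational and Gorenstein \cite{Bea}.

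\begin{thm}\label{general}
For any root of unity $q$ and any parameters $\tau$ the following holds.
\begin{enumerate}
\item $\Spec Z$ is an irreducible variety of dimension $2n$ with symplectic singularities. The $Z$-modules $H$ and $M$ are finitely generated and Cohen--Macaulay.
\item Over the smooth locus of $\Spec Z$, $H$ is an Azumaya algebra of degree $d$. The corresponding irreducible modules are free of rank $N$ over $A$.
\item The natural maps $Z\to Z(\mathsf S)$ and $H\to\End_{\mathsf S}(M)$ are isomorphisms. If $q=1$, then $\mathsf S=Z$.
\end{enumerate}
\end{thm}

\subsection{The center as an integral closure}
For $GL_n$ we shall also need the algebra in which $\tau$ is a variable. So in this subsection the ground ring $\Bbbk$ is $\CC$ or $K$; in the second case we adjoin $\tau$ to $F$. Put $C=\Bbbk[X^{\Lambda_0}]^W\otimes_\Bbbk\Bbbk[Y^{\Lambda_0'}]^W$.

\begin{prop}\label{center}
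The center $Z$ is the integral closure of $C$ in $F$. The modules $H$ and $M$ are finite and Cohen--Macaulay over $C$. The formation of $Z$ commutes with specialization of $\tau$.
\end{prop}
\begin{proof}
The first factor of $C$ is central in $\mathcal D$, and the second is central in $H$ by (F2). By (F1), $H$ and $M$ are, as $C$-modules, finite sums of copies of the regular ring $\Bbbk[X^\Lambda]\otimes\Bbbk[Y^{\Lambda'}]$. This proves the second claim, and shows that $Z$ is finite over $C$.

There are only finitely many distinct functions $c_a$. Choose $\Delta\in\Bbbk[X^{\Lambda_0}]^W$, nonzero for each value of $\tau$, which is divisible by their numerators and denominators and vanishes at all points with nontrivial stabilizer in $G$. Then
$$H[\Delta^{-1}]=\Bbbk[X^\Lambda][\Delta^{-1}]\rtimes\widetilde W .$$
This is a crossed product of $G$ with the regular ring $\Bbbk[X^\Lambda,P^{\Lambda_0'}][\Delta^{-1}]$, on whose spectrum $G$ acts freely. So it is Azumaya of degree $d$, and its center is regular with fraction field $F$. By (F2) the same holds for $H[\Delta'^{-1}]$, for some $\Delta'\in\Bbbk[Y^{\Lambda_0'}]^W$.

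The locus $\Delta=\Delta'=0$ has codimension at least two in $\Spec C$. Hence
\begin{equation}\label{hartogs}
B=B[\Delta^{-1}]\cap B[\Delta'^{-1}]
\end{equation}
for $B=H$ and $B=M$, and therefore for $B=Z$. Thus $Z$ is normal, which proves the first claim.

Since $Z$ is normal, the reduced trace maps $H$ to $Z$, and $d^{-1}\trd$ is a $Z$-linear projection onto $Z$. It commutes with specialization, because it does so on the Azumaya algebra $H[\Delta^{-1}]$. This proves the last claim.
\end{proof}

\subsection{The Poisson structure}\label{poisson}
Replace $h$ by $h+\hbar$. By (F1) this gives a flat deformation of $H$ over $\CC[[\hbar]]$. If $\tilde z$ lifts $z\in Z$, then $\hbar^{-1}[\tilde z,\cdot\,]$ induces a derivation of $H$. These derivations restrict to a Poisson bracket on $Z$. Computing in $\mathcal D$, we find that on $F$ it is given by
\begin{equation}\label{bracket}
\{X^\mu,P^\lambda\}=(\mu,\lambda)X^\mu P^\lambda,\qquad\{X^\mu,X^{\mu'}\}=\{P^\lambda,P^{\lambda'}\}=0 .
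\end{equation}
We use the following result of Brown and Gordon \cite[Theorem 4.2]{BG}.

\begin{lem}\label{BG}
Let a $\CC$-algebra $B$ be finite over a central affine Poisson subalgebra $B_0$, and let every Hamiltonian derivation of $B_0$ extend to a derivation of $B$. Then the isomorphism class of $B/\fm_zB$ is constant as $z$ runs over a symplectic leaf of $\Spec B_0$.
\end{lem}

Indeed, the pullback of $B$ to a Hamiltonian trajectory has a connection by algebra derivations, so it is locally trivial.

\subsection{Proof of Theorem~\ref{general}}
{\bf Proof of (1).} By Proposition~\ref{center}, only the statement about singularities remains. The bracket is nondegenerate where $\Delta\ne0$, by \eqref{bracket}, and where $\Delta'\neq0$, by (F2). On the smooth locus its degeneracy set is a divisor, so this set is empty. Let $\omega$ be the resulting symplectic form. Over the finite extension $F'=\CC(X^\Lambda,P^{\Lambda_0'})$ of $F$ it equals $\pm\sum d\log X^{\mu_i}\wedge d\log P^{\lambda_i}$, where $\mu_i,\lambda_i$ are dual rational bases.

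The trace of a regular form under a finite map is regular. So it suffices to show that $\omega$ is regular at each divisorial valuation $v$ of $F'$ which is nonnegative on $Z$. Such a $v$ is nonnegative on $H\cap F'$, since $H$ is integral over $Z$. In particular $v(X^\mu)=0$. Write $v(P^\lambda)=(\xi,\lambda)$ with $\xi\in\Lambda\otimes\QQ$, and let $\varpi$ be a uniformizer. Up to sign and a regular form, $\omega=d\log X^\xi\wedge d\log\varpi$.

Let $I$ be the set of $\alpha\in R$ such that the residue of $X^\alpha$ at $v$ is a constant. Each $d\log X^\alpha\wedge d\log\varpi$ with $\alpha\in I$ is regular, so it is enough to show that $\xi\in\QQ I$. The function $g_a=(1-X^{2a})c_a$ is a nonzero polynomial in $X^a$, and $g_{a_i}s_i\in H$. Multiplying along a reduced word, we get
$$\Bigl(\prod_{a\in S(\lambda)}g_a\Bigr)P^\lambda\in H .$$
Let $\lambda\in\Lambda_0'$ be orthogonal to $I$. No root in $S(\lambda)$ has gradient in $I$, so all these $g_a$ are units at $v$. Hence $v(P^\lambda)\ge0$. The same holds for $-\lambda$, so $(\xi,\lambda)=0$, as required.

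{\bf Proof of (2).} The smooth locus is a single leaf. By Lemma~\ref{BG}, $H/\fm_zH\cong\Mat_d(\CC)$ at each of its points, so $H$ is Azumaya there.

At a smooth point the localization $H_z$ is flat over $Z_z$ and over $A$. The Koszul complex then shows that $H/\fm_zH$ has finite flat dimension over $A$. As $A$ is self-injective, this module is projective. Projective modules are rigid, so its isomorphism class does not depend on the smooth point $z$. If $\Delta(z)\ne0$ it is free, because $H[\Delta^{-1}]=A\otimes(\CC[X^\Lambda][\Delta^{-1}]\rtimes\Lambda')$ and the second factor contains $Z$. The Krull--Schmidt theorem gives the claim.

{\bf Proof of (3).} Property \eqref{hartogs} passes from $M$ to $\mathsf S$, $Z(\mathsf S)$ and $\End_{\mathsf S}(M)$. So we may invert $\Delta$ or $\Delta'$. Then $Z$ is regular and $H$ is Azumaya. The Cohen--Macaulay module $M$ is locally free over $Z$, of rank $d^2/|W|=Nd$, so it is a progenerator for $H$. By Morita theory $H=\End_{\mathsf S}(M)$, and $\mathsf S$ is an Azumaya $Z$-algebra of degree $N$. If $q=1$, then $N=1$. \qed

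\section{Reduction to the case $q=1$}

Let $\ell$ be the order of $q$. Let $\ell_\alpha$ be the order of $q^{\nu_\alpha}$, except in case (c), where we put $\ell_\alpha=\ell$. Set $R_0=\{\ell_\alpha\alpha\}$ and $R_0'=\{\ell_\alpha\alpha'\}$. After rescaling the scalar product, $(R_0,R_0',\Lambda_0,\Lambda_0')$ is again of the kind considered in \S\ref{defgen}. In cases (a), (b) this follows from the identities $(\mu,\alpha')=\nu_\alpha(\mu,\alpha^\vee)$ and $(\alpha,\lambda)=\nu_\alpha(\alpha'^\vee,\lambda)$. In cases (c), (d) we have $\Lambda_0=\Lambda_0'=\ell\ZZ^n$.

Let $H^*$ be the algebra attached to these data, with $q=1$ and with parameters $\tau_\alpha^{\ell_\alpha}$. In case (c) the four remaining parameters of $H^*$ are defined as follows. We raise
$$\tau_n\upsilon_n,\quad-\tau_n/\upsilon_n,\quad q^{1/2}\tau_0\upsilon_0,\quad-q^{1/2}\tau_0/\upsilon_0$$
to the power $\ell$, and normalize by $\tau_n^*=\sqrt{-1}^{\,\ell-1}\tau_n^\ell$ and $\tau_0^*=\sqrt{-1}^{\,1-\ell}\tau_0^\ell$. A star marks objects attached to $H^*$. Both $Z$ and $Z^*$ are subrings of $F$, and their Poisson brackets are proportional.

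\begin{thm}\label{frob}
We have $f(Y)=f(Y^*)$ for all $f\in\CC[\Lambda_0']^W$, and $Z=Z^*$. For $GL_n$ the same holds over $K$.
\end{thm}
\begin{proof}
By Proposition~\ref{center} it suffices to prove the first equality, for each value of $\tau$. Put $c_\lambda=\prod_{a\in S(\lambda)}c_a$ and $\chi(\lambda)=\prod_j\tau_{b_j}^{\eta_j}$. We draw three consequences from (F3).
\begin{enumerate}
\item[(i)] $Y^\lambda=c_\lambda P^\lambda+\cdots$, where the other terms involve shorter elements of $\widetilde W$ in the same coset of the affine Weyl group.
\item[(ii)] $Y^\lambda\cdot1=\chi(\lambda)$ in the polynomial representation.
\item[(iii)] The coefficients of $Y^\lambda$ expand as power series in the $X^\alpha$, $\alpha>0$, and the constant term of $Y^\lambda$ is $\chi(\lambda)P^\lambda$. Indeed, $c_{b_j}$ has constant term $\tau_{b_j}^{\eta_j}$, so in \eqref{walk} only the product of the first summands contributes.
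\end{enumerate}
For $\lambda\in\Lambda_0'$ each string in $S(\lambda)$ consists of full periods. The identity $\prod_{j=1}^{l}(1-\rho^jx)=1-x^l$, for $\rho$ a primitive $l$-th root of unity, then gives $c_\lambda=c^*_\lambda$. Taking constant terms, we get $\chi(\lambda)=\chi^*(\lambda)$.

We may assume $R\neq\emptyset$. Let $\theta$ be the dominant short root of $R_0'$, and put $E=\sum_{\mu\in W\theta}Y^\mu$. This element is central, so it involves only translations $P^\nu$ with $\nu\in\Lambda_0'$. By (i) these $\nu$ lie in the root lattice of $R'$. We claim that they lie in the root lattice of $R_0'$. In cases (c), (d) this is clear. In cases (a), (b), $E$ does not depend on $\Lambda$. So we may take $\Lambda$ to be the weight lattice, and pair $\nu$ with the fundamental weights.

Every nonzero dominant element of the root lattice of $R_0'$ dominates $\theta$, so it gives a translation at least as long as $P^\theta$. Hence (i) and (ii) yield
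$$E=\sum_{\mu\in W\theta}\bigl(c_\mu(P^\mu-1)+\chi(\mu)\bigr).$$
The same formula holds in $H^*$, so $E=E^*$.

Now let $B=f(Y)-f(Y^*)$. The $Y$'s commute for every $q$, so $\{B,E\}=0$. By (iii) the expansion of $B$ has no constant term. If $B\ne0$, let $X^\beta g(P)$ be a nonzero term of minimal height; then $\beta\neq0$. By \eqref{bracket}, the coefficient of $X^\beta$ in $\{B,E\}$ is
$$g(P)\sum_{\mu\in W\theta}(\beta,\mu)\chi(\mu)P^\mu .$$
This is nonzero, because $W\theta$ spans the same space as $R$. So $B=0$.
\end{proof}

\section{The center in the case of $GL_n$}

In the rest of the paper $H$ is the algebra of $GL_n$. We put $\sigma=t^\ell$, $x_i=X_i^\ell$ and $p_i=P_i^\ell$, so that $d=\ell^nn!$. We rescale the bracket so that $\{x_i,p_j\}=\delta_{ij}x_ip_j$. The algebra over $K$ and its center are denoted by $\cH$ and $\cZ$.

\begin{thm}\label{iso}
For every root of unity $q$ and every $\tau\in\CC^*$ there is an isomorphism $Z\cong\cO(CM_{n,\sigma})$. For symmetric $f$ it sends $f(X^\ell)$ to $f(\sX)$ and $f(Y^\ell)$ to $f(\sY)$. In particular, the scheme $CM_{n,\sigma}$ is reduced, irreducible and normal.
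\end{thm}
\begin{proof}
By Theorem~\ref{frob}, $f_r(Y^\ell)=f_r(Y^*)$. The weight $\epsilon_1+\dots+\epsilon_r$ is minuscule, so by (i) above $f_r(Y^*)$ consists of its leading terms. These are exactly the right side of \eqref{RS}. Thus Propositions~\ref{closure} and~\ref{center} describe $\cO(\cM)^{GL_n}$ and $\cZ$ as the integral closure of the same ring in the same field. Both rings commute with specialization of $\tau$: the first because $GL_n$ is reductive, the second by Proposition~\ref{center}.
\end{proof}

\begin{prop}\label{leaves}
The symplectic leaves of $\Spec Z$ are the nonempty sets $\Sigma_\kappa$, and $\dim\Sigma_\kappa=2(n_0+r)$. The variety $\Spec Z$ is smooth if and only if $n=1$ or $e>n$.
\end{prop}
\begin{proof}
View $\sX,\sY$ as the monodromies of a local system on a punctured torus. We use three properties of the Goldman bracket on $\cO(GL_n^2)^{GL_n}$ \cite{Gol,FR}.
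\begin{itemize}
\item The bracket of the traces of two words is a linear combination of traces of words, given by a formula independent of $n$.
\item The closure of the locus where the commutator $\sX\sY\sX^{-1}\sY^{-1}$ lies in a given conjugacy class is a Poisson subvariety.
\item We have $\{\tr\sX^a,\tr\sX^b\}=\{\tr\sY^a,\tr\sY^b\}=0$ and $\{\tr\sX^a,\tr\sY^b\}=ab\tr(\sX^a\sY^b)$.
\end{itemize}
The second property applies to $CM_{n,\sigma}$. It also applies to the family $\{E_\zeta\}$, on which $\{x,y\}=e\,xy$. The bracket of $Z$ satisfies the formulas of the third property: its $Y$'s Poisson commute, and by \eqref{chart} the field $\{\tr\sX^a,\cdot\}$ acts by $\dot\sY=a\sY\sX^a$. So the two brackets agree on $C$, and hence on its finite extension $Z$.

Formula \eqref{decomp} defines a map
$$\psi_\kappa:CM^{irr}_{n_0}\times\{(\zeta_1,\dots,\zeta_r)\ \text{distinct}\}\to CM_{n,\sigma}$$
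with image $\Sigma_\kappa$. Divide the bracket on the $i$-th copy of $(\CC^*)^2$ by $k_i$. Then the source is a connected symplectic manifold, by \S\ref{points} and Theorem~\ref{general}, and $\psi_\kappa$ is Poisson by the first property.

The map $\psi_\kappa$ is an immersion. Indeed, the summands in \eqref{decomp} are pairwise nonisomorphic irreducible modules over the free group. By the Chinese remainder theorem, an element of the group algebra can be prescribed independently modulo the squares of their annihilators. So traces detect the first order deformations of each summand separately.

It follows that the Hamiltonian vector fields are tangent to $\Sigma_\kappa$ and span its tangent spaces. The sets $\Sigma_\kappa$ partition the variety, so they are its leaves. Finally, the smooth locus is the open leaf, and there is only one leaf exactly when $n=1$ or $e>n$.
\end{proof}

\section{Irreducible representations in the case of $GL_n$}

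\subsection{Formulation of the theorem}
Since $H$ is finite over $Z$, every irreducible $H$-module is finite dimensional and has a central character $z\in CM_{n,\sigma}$. Let $m$ be the order of $t$ if $t\ne1$, and let $m=\infty$ if $t=1$. A partition is \emph{$m$-regular} if no part occurs $m$ or more times. For $e<\infty$, let $\mathcal P_k$ be the set of $m$-regular partitions of $ke$ with empty $e$-core.

\begin{thm}\label{main}
Let $q$ be any root of unity and $\tau\in\CC^*$. There are finite dimensional algebras $B_k$, depending only on $q,\tau,k$, whose irreducible modules are labelled by $\mathcal P_k$, with the following property. If $z\in CM_{n,\sigma}$ has type $(k_1,\dots,k_r)$, then
$$H/\fm_zH\cong\Mat_b(\CC)\otimes B_{k_1}\otimes\dots\otimes B_{k_r},\qquad b=\frac{\ell^{n_0}\,n!}{\prod_i(k_ie)!}.$$
In particular, the irreducible $H$-modules with central character $z$ are labelled by $\mathcal P_{k_1}\times\dots\times\mathcal P_{k_r}$.
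\end{thm}

We write $H_n$ when the rank matters. For $n=ke$ we define $B_k=H_{ke}/\fm_zH_{ke}$, where $z$ is any point of $\Sigma_{(k)}$. By Lemma~\ref{BG} and Proposition~\ref{leaves} the choice of $z$ is irrelevant. We first prove the product decomposition, and then find the irreducible $B_k$-modules.

\subsection{Factorization}
The next lemma is a version of the first reduction theorem of Lusztig \cite{Lu}. Divide $\{1,\dots,n\}$ into consecutive blocks of sizes $n_0,\dots,n_r$. Put $W_J=\prod S_{n_i}$ and $H_J=\bigotimes H_{n_i}$. Let $U\subset(\CC^*)^n$ be the open set where $x_i/x_j\notin\{1,\sigma,\sigma^{-1}\}$ for $i,j$ in different blocks. The map $U/W_J\to(\CC^*)^n/S_n$ is \'etale. Let $H_U$ and $H_{J,U}$ be the base changes of $H$ and $H_J$ to $U/W_J$.

\begin{lem}\label{factor}
The algebra $H_U$ is the algebra of matrices of size $n!/\prod n_i!$ over $H_{J,U}$. The induced isomorphism of centers is Poisson and commutes with the maps to $U/W_J$.
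\end{lem}
\begin{proof}
The base change $\mathcal R$ of $\CC[X^{\pm1}]$ is a product of rings, indexed by the colorings $\mathbf c$ of $\{1,\dots,n\}$ with $n_i$ elements of color $i$. Let $1_{\mathbf c}$ be the corresponding idempotents, and let $\mathbf o$ be the coloring by blocks.

If $i$ and $i+1$ have different colors in $\mathbf c$, then $c_{a_i}$ is invertible on the corresponding factors of $\mathcal R$. So $s_i1_{\mathbf c}\in H_U$, and this element can replace $T_i1_{\mathbf c}$ as a generator. Thus $H_U$ is generated by $\mathcal R$ and by the following elements: the $\pi^{\pm1}1_{\mathbf c}$; the $s_i1_{\mathbf c}$ where $i,i+1$ have different colors; and the $T_i1_{\mathbf c}$ where they have the same color.

Let $w_{\mathbf c}\in S_n$ take $\mathbf o$ to $\mathbf c$ and preserve the order within each color. It is a product of simple reflections, each of which exchanges different colors. So the elements $w_{\mathbf c'}1_{\mathbf o}w_{\mathbf c}^{-1}$ lie in $H_U$, and they form a system of matrix units. The matrix entries of the three kinds of generators are, respectively, the elements $\pi^{\pm1}$ of the blocks, the identity, and the elements $T_j$ of the blocks. Hence $1_{\mathbf o}H_U1_{\mathbf o}=H_{J,U}$ inside the smash product. Both centers are thereby the same subring of $\CC(x,p)^{W_J}$, and both brackets are given by \eqref{bracket}.
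\end{proof}

\begin{proof}[Proof of the decomposition in Theorem~\ref{main}]
By Lemma~\ref{BG} we may move $z$ inside $\Sigma_\kappa$. Choose the first coordinates of the $\zeta_i$ to be general, and put $n_i=k_ie$ for $i\ge1$. The eigenvalues of $\sX$, grouped according to \eqref{decomp}, then give a point of $U/W_J$. Lemma~\ref{factor} provides points $z_i\in CM_{n_i,\sigma}$ with
$$H/\fm_zH\cong\Mat_{n!/\prod n_i!}\Bigl(\bigotimes_iH_{n_i}/\fm_{z_i}H_{n_i}\Bigr).$$
It also identifies the germ of $\Sigma_\kappa$ at $z$ with the product of the germs of the leaves through the $z_i$.

By \eqref{decomp}, the characteristic polynomial of $\sX$ on any germ of a leaf varies in a set of half the dimension of the leaf. Along $\Sigma_\kappa$, the block number $0$ of eigenvalues varies in dimension $n_0$, and each other block in dimension $1$. So $z_0$ lies on the open leaf, and each other $z_i$ lies on a leaf of dimension two, which can only be $\Sigma_{(k_i)}$. The corresponding factors are $\Mat_{\ell^{n_0}n_0!}(\CC)$, by Theorem~\ref{general}, and $B_{k_i}$.
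\end{proof}

\subsection{A subalgebra with triangular decomposition}
Let $\phi$ be the automorphism of $\mathcal D$ which fixes the $X_i$ and $S_n$ and sends $P_i$ to $(1-X_i)^{-1}P_i$. Put
$$\pi_-=\phi(\pi^{-1})=\pi^{-1}(1-X_1),\qquad D_i=\phi(Y_i^{-1}).$$
Let $H^+\subset H$ be generated by $A$, $\pi$ and $\pi_-$. It is graded by $\deg A=0$, $\deg\pi=1$, $\deg\pi_-=-1$. It contains the $Y_i$ and $D_i$, and also the $X_i$, since $\pi\pi_-=1-X_1$. Inverting its central elements $\prod X_i^\ell$ and $\prod Y_i^\ell$ gives $H$.

This is the cyclotomic algebra of level one of \cite{BF,BEF}. We include a proof of the next lemma because we need it for all parameters.

\begin{lem}\label{PBW}
For all $q$ and $\tau$, multiplication identifies $\CC[Y]\otimes A\otimes\CC[D]$ with $H^+$.
\end{lem}
\begin{proof}
The subalgebra generated by $A$ and $\pi$ is $\CC[Y]A$. The one generated by $A$ and $\pi^{-1}$ is $A\,\CC[Y^{-1}]$, so $A$ and $\pi_-$ generate $A\,\CC[D]$. Let $A'\subset A$ be generated by $T_2,\dots,T_{n-1}$. We have $A=A'+A'T_1A'$, $A'\pi\subset\pi A$ and $\pi_-A'\subset A\pi_-$. Moreover
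$$\pi_-\pi=1-qX_n\in A+A\pi\pi_-A,\qquad \pi_-T_1\pi=\pi T_{n-1}^{-1}\pi_-+\tau-\tau^{-1}.$$
The last formula follows from $(1-X_1)T_1=T_1^{-1}(1-X_2)+\tau-\tau^{-1}$. Hence $\pi_-A\pi\subset A+A\pi A\pi_-A$. So every $\pi$ can be moved to the left of every $\pi_-$, which proves surjectivity.

Let $\phi_0$ be the automorphism of $H$ induced by $P_i\mapsto X_i^{-1}P_i$. The automorphism $\gamma=\varepsilon\phi_0\varepsilon$ fixes $A$ and the $Y_i$, and sends $X_1$ to $Y_1^{-1}X_1$. Since $D_1=Y_1^{-1}(1-X_1)$ and $D_{i+1}=T_iD_iT_i$, we get $D_i=Y_i^{-1}-\gamma(X_i)$. Grade $H$ by total degree in $X$. The top component of $Y^\mu T_wD^\nu$ is $\pm\gamma(Y^\mu T_wX^\nu)$, and these elements are linearly independent by (F1).
\end{proof}

Let $\cH^+\subset\cH$ and $\cH^{*+}\subset\cH^*$ be the corresponding algebras over $K$. Using Theorem~\ref{frob}, we put
$$\cZ^+=Z(\cH^+)\cap Z(\cH^{*+})\subset\cZ .$$
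We have $\phi(p_i)=p_i/(1-x_i)$, so $\phi$ and $\phi^*$ agree on $F$. By \eqref{chart} they act there by $\sY\mapsto\sY(1-\sX)^{-1}$. Thus for every symmetric polynomial $f$ the ring $\cZ^+$ contains $f(X^\ell)$, $f(Y^\ell)$ and
\begin{equation}\label{D}
f(D^\ell)=f(D^*)=f\bigl((1-\sX)\sY^{-1}\bigr).
\end{equation}

By Lemma~\ref{PBW}, the algebras $\cH^+$, $\cH^{*+}$ and $\cZ^+$ are finite over the ring generated by $K$ and the elements $f(Y^\ell)$, $f(D^\ell)$. The same lemma shows that the deformation of \S\ref{poisson} restricts to flat deformations of $\cH^+$ and $\cH^{*+}$. Therefore $\cZ^+$ is a graded affine Poisson algebra, and Lemma~\ref{BG} applies to $\cZ^+\subset\cH^+$. Inverting $\det\sX$ and $\det\sY$ in $\cZ^+$ gives $\cZ$. So $\Spec\cZ$ is open in $\Spec\cZ^+$, and over this open set $\cH^+$ coincides with $\cH$.

\subsection{Representations at the fixed points}
We recall some facts about the finite Hecke algebra \cite{Mat}.
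\begin{itemize}
\item The irreducible $A$-modules $U^\lambda$ are labelled by the $m$-regular partitions of $n$, and $U^\lambda$ is a quotient of the Specht module $S^\lambda$.
\item The Jucys--Murphy elements have eigenvalues $t^{c(\square)}$ on $S^\lambda$, where $c(\square)$ runs over the contents of the boxes of $\lambda$.
\item For $t\ne1$, two Specht modules lie in the same block if and only if the partitions have the same $m$-core.
\item Two partitions of $n$ have the same $e$-core if and only if they have the same multiset of contents modulo $e$.
\end{itemize}

For an $A$-module $V$ put $\operatorname{Ind}V=H^+\otimes_{A\CC[D]}V=\CC[Y]\otimes V$, where the $D_i$ act on $V$ by zero. The element $X_1=1-\pi\pi_-$ acts on $V$ by $1$, so the $X_i$ act on $V$ as the Jucys--Murphy elements. The degree zero part of $\cZ^+$ acts on $V$ through a homomorphism to the center of $A$. We extend this homomorphism by zero in the other degrees, and compose it with the central character of the Specht module over $K$. For every partition $\lambda$ of $n$ this gives a section $\tau\mapsto z_\lambda(\tau)$ of $\Spec\cZ^+\to\Spec K$. At $z_\lambda(\tau)$ the eigenvalues of $\sX$ are the numbers $\sigma^{c(\square)}$.

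Call a point of $\Spec\cZ^+$ \emph{fixed} if all homogeneous elements of nonzero degree vanish there.

\begin{lem}\label{lowest}
Fix $\tau$. The irreducible $H^+$-modules whose central character is a fixed point are the pairwise nonisomorphic modules $L(\lambda)$, where $\lambda$ is $m$-regular and $L(\lambda)$ is the irreducible graded quotient of $\operatorname{Ind}U^\lambda$. The central character of $L(\lambda)$ is $z_\lambda(\tau)$. Every fixed point over $\tau$ has this form.
\end{lem}
\begin{proof}
By Lemma~\ref{PBW}, a proper graded submodule of $\operatorname{Ind}U^\lambda$ has no component in the lowest degree. So $L(\lambda)$ is well defined. Central elements of nonzero degree act on it by zero, so its central character is $z_\lambda(\tau)$ and it is finite dimensional.

Conversely, the fiber of $\cH^+$ at a fixed point is a nonzero finite dimensional graded algebra. Its irreducible modules $L$ are therefore gradable. The lowest component of $L$ is killed by the $D_i$. By Lemma~\ref{PBW} it is an irreducible $A$-module $U^\lambda$, and it is the whole common kernel of the $D_i$. Hence $L=L(\lambda)$ for a unique $\lambda$.
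\end{proof}

\begin{lem}\label{cores}
Let $e<\infty$. Then $z_\lambda(\tau)=z_\mu(\tau)$ if and only if $\lambda$ and $\mu$ have the same $e$-core.
\end{lem}
\begin{proof}
The eigenvalues of $\sX$ show that the condition is necessary. For the converse, let $z^*_\lambda$ be the sections defined in the same way by $\cH^{*+}$. Suppose that $\tau'$ is not a root of unity. By Lemma~\ref{lowest} applied to $H^{*+}$, the fixed point $z_\lambda(\tau')$ equals $z^*_\nu(\tau')$ for some $\nu$. Comparing eigenvalues of $\sX$, we see that $\lambda$ and $\nu$ have the same contents, so $\nu=\lambda$. Such $\tau'$ are dense, so $z_\lambda=z_\lambda^*$ identically.

The finite Hecke algebra $A^*$ has parameter $\sigma$. If $e>1$, its blocks are given by the $e$-cores, and the claim follows. If $e=1$, then $T_i^*=\pm s_i$, and $H^{*+}$ is the smash product of $S_n$ with the polynomial ring in the $p_i$ and $(1-x_i)/p_i$. Its center has only one fixed point, so all $z_\lambda^*(\tau)$ coincide.
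\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
Let $n=ke$. We must show that the irreducible $B_k$-modules are labelled by $\mathcal P_k$. Consider the graded Poisson homomorphism
$$\psi_{(k)}^*:\cZ^+\to\CC[x^{\pm1},y^{\pm1}],\qquad\{x,y\}=(e/k)\,xy .$$
On $E_{(x,y)}$ the operator $(1-\sX)\sY^{-1}$ is a weighted cyclic shift, and its $e$-th power is $y'=(1-x)/y$. So on $E_{(x,y)}^{\oplus k}$ the characteristic polynomials of $\sX$, $\sY$ and $(1-\sX)\sY^{-1}$, in a variable $w$, are
$$(w^e-x)^k,\qquad(w^e-y)^k,\qquad(w^e-y')^k .$$
By \eqref{D}, the image of $\cZ^+$ contains $\CC[y,y']$ and is finite over it. It also lies in the fraction field of $\CC[y,y']$, so the two rings are equal.

Thus $\Spec\cZ^+$ contains the plane with coordinates $y,y'$ as a closed Poisson subvariety, with
$$\{y,y'\}=(e/k)\,x=(e/k)(1-yy').$$
The set $yy'\ne1$ is a single leaf. It contains $\Sigma_{(k)}$ and also the origin $o$, which is a fixed point. Lemma~\ref{BG} gives
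$$B_k\cong\cH^+/\fm_o\cH^+ .$$

At $o$ the characteristic polynomial of $\sX$ is $(w^e-1)^k$. By Lemma~\ref{lowest}, $o=z_\mu(\tau)$ for some $\mu$. The contents of $\mu$ are equidistributed modulo $e$, as are those of the partition $(n)$, so $\mu$ has empty $e$-core. By Lemmas~\ref{lowest} and~\ref{cores}, the irreducible $B_k$-modules are exactly the $L(\lambda)$ with $\lambda\in\mathcal P_k$.
\end{proof}

\begin{rema}
If $t\ne1$ and $e<\infty$, then $e$ divides $m$, and deleting $m$ equal rows of a partition does not change its $e$-core. Hence
$$\sum_{k\ge0}|\mathcal P_k|\,w^k=\prod_{j\ge1}\frac{1-w^{jm/e}}{(1-w^j)^e}.$$
For $t=1$, $\mathcal P_k$ is the set of all partitions of $k$.
\end{rema}

\subsection{The Azumaya locus}

\begin{cor}
If $t\ne-1$, the Azumaya locus of $H$ is the smooth locus of $\Spec Z$. If $t=-1$, it is the union of the leaves $\Sigma_\kappa$ with $k_ie\le2$ for all $i$.
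\end{cor}
\begin{proof}
The partitions $(ke)$ and $(ke-1,1)$ show that $|\mathcal P_k|\ge2$, unless $ke=1$, or $ke=2$ and $t=-1$. A leaf with $k_ie=1$ for all $i$ is open. By Theorem~\ref{main} it remains to show that $H_2$ is Azumaya at a singular point $z$ when $t=-1$. There is one irreducible module $V$ at $z$. By the Artin--Procesi theorem it suffices to show that $\dim V=d$.

Specializing general modules along a curve, we see that the reduced trace at $z$ is the character of a module of dimension $d$. So it equals $j\tr_V$ for some integer $j\geq1$. On $\CC[X^{\pm1}]$ the reduced trace is the sum over $G$. Hence $j$ times the multiplicity of an $X$-weight in $V$ is the order of its stabilizer in $G$.

If $\ell$ is odd, then $x_1=-x_2$ at $z$. The stabilizers are trivial, so $j=1$. If $\ell$ is even, then $x_1=x_2$, and there is a weight $(\xi,\xi)$ with stabilizer of order $2$. Its generalized weight space is stable under $T_1$. If this space were a line, the relation $T_1X_1T_1=X_2$ would give $T_1^2=1$ on it. But the eigenvalues of $T_1^2$ are $t^{\pm1}=-1$. So again $j=1$.
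\end{proof}

In particular, $H$ is an Azumaya algebra exactly in the following cases: $n=1$; $e>n$; $t=-1$ and $n=2$; $t=-1$, $n=3$ and $\ell$ is odd. In the last two cases its center is singular.

\end{document}
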